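\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HFL}{\widehat{HFL}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}

\begin{document}

\title{Knot Floer homology and the finiteness of L--space knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $S^3$ contains only finitely many L--space knots of each genus, as conjectured by Hedden--Watson and Baker--Motegi. In particular, knot Floer homology determines every L--space knot up to finitely many possibilities.

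The proof carries the relation between knot Floer homology and fixed points of the monodromy into the lower Alexander gradings.
\end{abstract}

\section{Introduction}

Knot Floer homology \cite{OSzKnot,Ras} detects the genus of a knot in $S^3$ \cite{OSzGenus}, and its top term tells whether the knot is fibered \cite{Gh,NiFibred}. For a fibered knot, the next-to-top term controls the fixed points of the monodromy, by work of Baldwin--Hu--Sivek \cite{BHS}, Ni \cite{NiFP} and Ghiggini--Spano \cite{GS}.

These results say the most about L--space knots. We work over $\F=\Z/2\Z$. A rational homology sphere $Y$ is an {\it L--space} if $\dim\HF(Y)=|H_1(Y)|$, and $K\subset S^3$ is an {\it L--space knot} if it has a positive L--space surgery. Such a knot is fibered, and $\HFK(K)$ has dimension at most one in each Alexander grading \cite{OSzLens}. So if $K$ is hyperbolic, its pseudo-Anosov monodromy has no fixed point. This led to the classification of L--space knots of genus two \cite{FRW}.

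Hedden--Watson \cite{HW} conjectured that an L--space knot shares its knot Floer homology with only finitely many knots. Baker--Motegi \cite{BM1} formulated the conjecture in terms of the genus. Our main theorem proves it.

\begin{thm}\label{thm:Main}
For every $g$, there are only finitely many L--space knots of genus $g$ in $S^3$.
\end{thm}

\begin{cor}\label{cor:Main}
(a) If $K$ is an L--space knot, for example a positive torus knot, then only finitely many knots have the same bigraded knot Floer homology as $K$.

(b) For every $p$, only finitely many L--spaces with $|H_1|=p$ are obtained by surgery on knots in $S^3$.
\end{cor}

Fixed points alone do not give Theorem~\ref{thm:Main}, since one surface can carry infinitely many conjugacy classes of fixed point free pseudo-Anosov maps \cite{AFT}. A bound on the whole of $\HFK$ is not enough either, since there are infinitely many hyperbolic fibered knots with the same knot Floer homology \cite{HW}.

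An infinite family of monodromies must become complicated either in a subsurface which is not an annulus, or by twisting along curves. We exclude the two possibilities separately. Let $d_W$ be the subsurface projection distance \cite{MM}, and let $T_c$ be the Dehn twist along $c$.

\begin{thm}\label{thm:Sub}
For every $g$ there is a constant $C$ with the following property. If $\Lambda^{\pm}$ are the invariant laminations of the monodromy of a hyperbolic L--space knot of genus $g$, then $d_W(\Lambda^+,\Lambda^-)\le C$ for every proper non-annular subsurface $W$ of the fiber.
\end{thm}

\begin{thm}\label{thm:Twist}
Let $c_1,\dots,c_m$, $m\ge1$, be curves in successive fibers of the mapping torus of $\psi$, whose union has hyperbolic exterior. Then there is no sequence of L--space knots $K_j$ with monodromies
$\psi\, T_{c_1}^{n_1(j)}\cdots T_{c_m}^{n_m(j)}$
such that $|n_i(j)|\to\infty$ for every $i$.
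\end{thm}

For Theorem~\ref{thm:Sub}, let $k$ be the first time at which $W$ returns to meet itself. We show that the Alexander grading $g-k$ sees this return map, much as the grading $g-1$ sees the monodromy. For Theorem~\ref{thm:Twist}, we show that a large twist along $c_1$ can be hidden from Floer homology only if surgery on $c_1$ unknots another $c_i$. In an L--space, a certain Floer group is then strictly larger for $c_i$ than for $c_1$, so this cannot happen to every curve. The proof uses compactness, and gives no explicit bound on the number of knots.

\subsection{Comparisons with earlier work}

Finiteness was known under extra hypotheses on the monodromy. The work of Aougab--Futer--Taylor \cite{AFT} gives it when every essential nonperipheral curve meets its image. Their results cover the case $k=1$ above, and we use them for this case. Schmalian--Sivek \cite{SS} proved finiteness when all the singularities of the invariant foliations have an even number of prongs. Baker--Motegi \cite{BM1,BM2} studied the conjecture for families obtained by twisting along an unknot. Baldwin--Hanselman--Sivek \cite{BHanS} proved a finiteness theorem for fibered knots which takes Floer homology in cyclic branched covers as its input.

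Two of our tools are adapted from elsewhere. The exact triangle behind Lemma~\ref{lem:Ineq}(b) is a form of Nahm's $2$--surgery triangle \cite{Nahm}. The use of sheaves in Section~\ref{sect:Twist} is suggested by the mirror description of the punctured torus \cite{LP}.

\subsection{Organization}

In Section~\ref{sect:Surgery}, we study surgery on a curve in a fiber. Theorems~\ref{thm:Sub} and~\ref{thm:Twist} are proved in Sections~\ref{sect:Sub} and~\ref{sect:Twist}, which are independent of each other. In Section~\ref{sect:Main}, we deduce Theorem~\ref{thm:Main} and Corollary~\ref{cor:Main}.

\section{Surgery on a curve in a fiber}\label{sect:Surgery}

We ignore Maslov gradings, and we give link exteriors meridional sutures. Twisting by $1$--cycles $\omega_i$ means that a domain $D$ is counted with weight $\prod t_i^{\omega_i\cdot D}$. Dimensions of twisted groups are taken over the field of rational functions. They can only go up when the variables are specialized.

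Let $R$ be a decomposing surface in a sutured manifold. The {\it depth} of a Spin$^c$ structure with respect to $R$ is half the difference between $\langle c_1,[R]\rangle$ and its value on outer Spin$^c$ structures \cite{Ju}. If $R$ bounds a knot, possibly with closed components, this is the distance of the Alexander grading from its extremal value, which is $(1-\chi(R))/2$ up to sign. We use the following facts.

\begin{itemize}
\item[(F1)] If $R$ has no sphere component, Floer homology vanishes in negative depth, for any twisting. If $P$ is a sphere, it vanishes when $\langle c_1,[P]\rangle\ne0$, and it is annihilated by $1+\prod t_i^{\omega_i\cdot P}$. See \cite{Ju,NiSphere}.
\item[(F2)] If $R$ has no closed component and each of its boundary components crosses the sutures, the depth zero summand is $SFH$ of the decomposed manifold. Decomposing along a product annulus with a boundary component that is homologically nontrivial in $R_{\pm}$ does not increase $\dim SFH$. See \cite[Theorem~1.3]{Ju}.
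\item[(F3)] For an irreducible sutured manifold bounded by incompressible tori, the support of $SFH$ is symmetric, and the maximum of $\langle c_1,\cdot\rangle$ on it is the sutured Thurston norm \cite{FJR}.
\item[(F4)] If $R$ is a taut surface bounding a knot with irreducible exterior, the depth zero summand is nonzero for generic twisting \cite[Theorem~3.8]{NiSphere}, hence for every twisting.
\end{itemize}

\subsection{The surgery formula}

Let $J$ be any framed knot in a closed $3$--manifold $Y$. Let $A$ be its knot Floer complex over $\F[[\sU,\sV]]/(\sU\sV)$. Let $B$ be $\widehat{CF}(Y)$ twisted by $J$, with coefficients in the module $\F[[t,t^{-1}]]$ of two-sided series. Zemke's form \cite{Ze} of the Ozsv\'ath--Szab\'o surgery formula says that
\begin{equation}\label{eq:Cone}
\widehat{CF}(Y_n(J))\simeq\mathrm{Cone}(v+t^nh\colon A\to B),
\end{equation}
where $v\sV=tv$, $h\sU=t^{-1}h$ and $v\sU=h\sV=0$. For a link there is a cube of this form, with one direction for each component.

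The proof of (\ref{eq:Cone}) takes place in a torus summand of the Heegaard surface. So we may also twist by a cycle disjoint from $J$, or carry along another link whose basepoints are blocked. In the latter case $\widehat{CF}$ becomes $\widehat{CFL}\otimes\F^2$, and the formula respects the depth with respect to a surface disjoint from $J$. The next lemma holds in this generality.

\begin{lem}\label{lem:Ineq}
Let $y_n=\dim\HF(Y_n(J))$, and let $\tau$ be the dimension of $\HF(Y)$ twisted by $J$.

(a) For $r\ge2$ we have $|y_n-y_{n+r}|\le r\tau\le y_n+y_{n+r}$. In particular, $|y_n-y_{n+1}|\le5\tau$ and $y_n/n\to\tau$.

(b) $\dim\HFK(J)\le\dim H_*(A/(\sU+\sV))\le y_n+y_{n+2}$.

(c) Suppose that $J$ has a Seifert surface of genus one. In a given Spin$^c$ structure on $Y$, let $e=\dim\HFK(J,1)$, let $y=\dim\HF(Y)$, and let $\tau'$ be the dimension of $\HF$ of the zero-surgery, twisted by the core. Then $\tau'\le2e\le\tau'+2y$.
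\end{lem}
\begin{proof}
Let $f=\sum_{i=0}^ra_it^i\in\overline{\F}[t]$ satisfy $a_0=a_r$, and put $\tilde f=a_0+\sum_{i\ge1}(a_i\sV^i+a_{r-i}\sU^i)$. Then $(v+t^{n+r}h)\tilde f=f\cdot(v+t^nh)$, so we get a chain map from $\widehat{CF}(Y_n)$ to $\widehat{CF}(Y_{n+r})$. For generic $f$, the element $\tilde f$ is a unit, and the homology of the cone of this map has dimension $r\tau$. This proves (a).

For $r=2$ and $f=t$, the cone is $A/(\sU+\sV)=C/\sU^2$, where $C$ is the knot Floer complex over $\F[[\sU]]$ with $\sV=\sU$. Over this discrete valuation ring, $\dim H_*(C/\sU^2)\ge\dim H_*(C/\sU)$. This proves (b).

In (c), the zero-surgery is computed by the cone of $\hat v+t\hat h\colon\widehat A_0\to\widehat{CF}(Y)$. In a reduced model, the cone of $\hat v$ is equivalent to the cone of an endomorphism of $\HFK(J,1)$, given by a vertical arrow of length one followed by a horizontal arrow of length one. In the top Alexander grading this is the whole coefficient of $\sU\sV$ in $\partial^2$, so it is zero. Thus the homology of the cone of $\hat v$ has dimension $2e$. The rank of $\hat v_*+t\hat h_*$ lies between the rank of $\hat v_*$ and $y$, which proves (c).
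\end{proof}

\subsection{Fixed points}

Let $S$ be a compact, connected, oriented surface with connected boundary. Let $M_\psi$ be the mapping torus of a diffeomorphism $\psi$ of $S$ fixing $\partial S$. It is the exterior of a fibered knot. A curve $c$ in a fiber has a surface framing $\lambda$. Let $M_\psi(c)$ be the result of $\lambda$--surgery on $c$, and let $c^*$ be the core. Taking depth with respect to $S$, we define
\begin{align*}
r_d(\psi)&=\text{the dimension of $SFH(M_\psi)$ in depth $d$},\\
\tau_d(\psi,c)&=\text{the dimension of $SFH(M_\psi(c))$ in depth $d$, twisted by $c^*$}.
\end{align*}
The integral surgeries on $c^*$ give the mapping tori of the maps $\psi T_c^n$.

\begin{lem}\label{lem:Fix}
Let $c$ be essential. If $\psi(c)$ is not isotopic to $c$, then $\tau_1(\psi,c)$ is the geometric intersection number $i(c,\psi(c))$. Otherwise $\tau_1(\psi,c)\le2$.
\end{lem}
\begin{proof}
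Ni \cite[Section~4]{NiFP} identifies $r_1(\psi)-1$ with the rank of the symplectic Floer homology of a fixed point free extension of $\psi$ to a closed surface. By Cotton-Clay's formula (\cite{CC}, \cite[Theorem~1.3]{NiFP}), this differs from the Nielsen number $N(\psi)$ by an amount bounded in terms of $S$. So $\tau_1=\lim N(\psi T_c^n)/n$ by Lemma~\ref{lem:Ineq}(a). If $\psi$ preserves $c$, the twists create at most $2n+O(1)$ fixed points.

Otherwise, arrange that $c$ and $c'=\psi(c)$ are hyperbolic geodesics, and that $T_c^n$ is a linear twist in a thin annulus $N_c$ about $c$. For a generic such $\psi$, the map $f=\psi T_c^n$ has $O(1)$ fixed points outside $N_c$. Near each point of $c\cap c'$ it has $n+O(1)$ nondegenerate fixed points, one for each number $w\in[0,n]$ of turns. It remains to show that all but $O(1)$ of these are alone in their Nielsen classes.

Suppose that a lift $\tilde f$ fixes a lift $x$ of such a point, and also fixes $y\ne x$. Then $y$ is not in the lift of $N_c$ containing $x$. The map $\tilde f$ matches the lifts of $N_c$ met by the geodesic $[x,y]$ with the lifts of $\psi(N_c)$ met by it. Say there are $s$ of each. A geodesic which follows $c$ for a long time crosses $c'$ proportionally often, and vice versa. So the projections of $[x,y]$ to the cores of these $2s$ lifts have total length at most $Cs$, with $C$ independent of $n$. On the other hand, measure the signed lengths of the projections in turns. Up to $O(1)$, they differ by $n$ for a matched pair that is crossed completely, and by $w$ or $n-w$ for the pair containing $x$. Hence
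\[
\max(s-2,0)\,n+\min(w,n-w)\le C's.
\]
For large $n$ this forces $s\le2$, so $\min(w,n-w)$ is bounded.
\end{proof}

\subsection{Destabilization}\label{subsect:Destab}

Put $\beta=c$ and $\alpha=\psi(c)$. We obtain $M_\psi(c)$ from $S\times[0,1]$ by attaching $2$--handles along $\alpha\times0$ and $\beta\times1$, and gluing the two resulting surfaces $S_\alpha$ and $S_\beta$. Every such gluing arises from some $\psi$. We call $R=S_\alpha=S_\beta$ the {\it thin surface}. Depth one for $S$ is depth zero for $R$. If $c$ separates, then $R$ has one closed component, which does not separate $M_\psi(c)$.

Suppose that $\alpha$ and $\beta$ are isotopic. If they are nonseparating, then $M_\psi(c)$ contains a nonseparating sphere. If they separate, it is a connected sum of two bundles, whose fibers are the components of $R$.

Suppose that $\alpha$ and $\beta$ are disjoint and not isotopic. As in \cite{ST}, we can exchange the order of the two handles. Then $R$ becomes the middle level and $S_{\alpha,\beta}$ becomes the thin one. A closed component of $R$ misses both handles and is parallel to the closed components of $S_{\alpha,\beta}$, so we keep only one of these surfaces. We get $M_\psi(c)=M_{\psi'}(c')$, where $\psi'$ is a map of the bounded component of $R$. We call this a {\it destabilization}.

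\begin{lem}\label{lem:Thin}
Let $R$ be a surface bounding a knot, with no sphere component. Fix a twisting which is nontrivial on every torus component of $R$. Then surgery on an essential curve in $R$, with the surface framing, kills the depth zero summand. The dimension of this summand is unchanged by regluing along $R$.
\end{lem}
\begin{proof}
After the surgery, $R$ compresses. Either no sphere appears and the Euler characteristic goes up, or a torus becomes a sphere on which the twisting is nontrivial. In both cases (F1) applies. The last assertion follows from the surgery exact triangle.
\end{proof}

\begin{lem}\label{lem:Lspace}
Let $K$ be an L--space knot with fiber $F$, monodromy $\varphi$ and exterior $M$, and let $c\subset F$ be essential.

(a) Intersection with $c^*$ is injective on $H_2(M(c))$, and $M(c)$ has no nonseparating sphere.

(b) Suppose that $K$ is hyperbolic, $c$ is nonperipheral, and $c,\varphi(c),\dots,\varphi^{k-1}(c)$ are disjoint. Compress $F$ along $\varphi(c),\dots,\varphi^{k-1}(c)$, and let $\widehat S$ be the bounded component. Then $M(c)=M_{\hat\psi}(c)$ for a map $\hat\psi$ of $\widehat S$ with $\hat\psi(c)=\varphi^k(c)$. The summand of depth at most $k$ for $F$ is the summand of depth one for $\widehat S$. If $T$ is a product of twists along curves disjoint from the $k$ given curves, then
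\[
\sum_{d\le k}\tau_d(\varphi T,c)\le\tau_1(\hat\psi,c)\le\max\{2,\,i(c,\varphi^k(c))\}.
\]
\end{lem}
\begin{proof}
(a) A class orthogonal to $c^*$ comes from the exterior of $K\cup c\subset S^3$, whose second homology is generated by the boundary tori. So it is zero. A nonseparating sphere would make $c$ an unknot with $\lambda=0$ \cite{Gabai}. This is impossible, because $F$ is quasipositive \cite{Hedden} and so are its essential subannuli \cite{Rudolph}.

(b) We destabilize $k-1$ times. After $l$ steps, the two curves are $c$ and $\varphi^{l+1}(c)$, in $F$ compressed along the intermediate translates. Suppose that they are isotopic for some $l<k-1$. By (a) they separate. Let $O$ be the component of $F\setminus(c\cup\dots\cup\varphi^l(c))$ containing $\partial F$. Then $O$ and $\varphi(O)$ are nested, hence isotopic, which is impossible for a pseudo-Anosov map. So all $k-1$ steps can be done. The depth for $F$ is $k-1$, plus the depth for $\widehat S$, plus a nonnegative multiple of the depth for the closed component of the thin surface. The last term vanishes in depth one for $\widehat S$, which gives the assertion on depths.

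By Lemma~\ref{lem:Thin} we may assume that $T=\mathrm{id}$. By (a), twisting by $c^*$ is generic, so it gives a dimension no larger than twisting by the new core. Now apply Lemma~\ref{lem:Fix}.
\end{proof}

\begin{lem}\label{lem:Hyp}
Let $\psi$ be pseudo-Anosov, and let $c_1,\dots,c_m$ be essential nonperipheral curves in distinct fibers of $M_\psi$. Their exterior is hyperbolic, unless two of them cobound a vertical annulus disjoint from the others.
\end{lem}
\begin{proof}
Cut along fibers into blocks $(S\times I)\setminus c_i$. The exterior is irreducible since the blocks are, and it is not Seifert fibered since it has a hyperbolic filling. An essential torus can be isotoped to meet the blocks in essential annuli. Each of these is vertical, or has both ends on one side and turns around $c_i$. They are not all vertical, since $\psi$ has no periodic curve. Two consecutive turning annuli give a vertical annulus from the top of some $c_i$ to the bottom of some $c_{i'}$, and $i\ne i'$ for the same reason.
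\end{proof}

\section{Large subsurface projections}\label{sect:Sub}

In this section, we prove Theorem~\ref{thm:Sub}.

\subsection{A growth estimate}

Let $S$ be as before, with a hyperbolic metric. All arcs and curves will be geodesics. Fix a system of arcs $\boldsymbol\alpha$ cutting $S$ into a disk, and a dual system $\boldsymbol\beta$. A path spells a word in either system, by the arcs that it crosses. A sequence of arcs or multicurves {\it winds along} a measured lamination $\nu$ if every finite word spelled by a leaf of $\nu$ occurs in them a number of times tending to infinity.

Let $N$ be a balanced sutured manifold containing $S$ as a decomposing surface, with $\partial S$ crossing the sutures twice. Let $N_\psi$ be the result of regluing along $S$ by $\psi$, and let $E(\psi)$ be the dimension of $SFH(N_\psi)$ in depth one. For nonseparating curves $a,b\subset S$, let $N(a,b)$ be obtained by decomposing $N$ along $S$, and attaching $2$--handles along $a$ and $b$ to the two copies of $S$.

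\begin{prop}\label{prop:Growth}
Let $V\subset S$ be an essential subsurface with connected complement, and let $\nu^{\pm}$ be measured laminations in $V$ with $i(\nu^+,\nu^-)>0$. Suppose that

(1) $\dim SFH(N(a,b))\ge i(a,b)$ whenever $a,b\subset V$ are independent in $H_1(V;\F)$;

(2) $\psi_j^{\pm1}(\partial V)$ winds along $\nu^{\pm}$, and so does every sequence of essential arcs in $V$ which do not cross $\psi_j^{\pm1}(\partial V)$.

Then $E(\psi_j)/(1+i(\partial V,\psi_j(\partial V)))\to\infty$.
\end{prop}
\begin{proof}
By the bordered sutured pairing theorem \cite{Zarev} and \cite[Section~3]{LOTFaithful}, the depth one summand is computed by a box tensor product $\mathcal P\boxtimes\mathcal A(\psi)$. Here $\mathcal P$ is a bounded type $DD$ bimodule for $N$ cut along $S$, which does not depend on $\psi$. The type $AA$ bimodule $\mathcal A(\psi)$ is generated by $\boldsymbol\alpha\cap\psi(\boldsymbol\beta)$. (The statement is symmetric in $\psi$ and $\psi^{-1}$, so the convention does not matter.) Its operations count immersed polygons with convex corners at two generators. The boundary of a polygon is a chain of $\boldsymbol\alpha$--arcs and a chain of $\psi(\boldsymbol\beta)$--arcs, with consecutive arcs of a chain joined by chords in $\partial S$. Since $\mathcal P$ is bounded, only polygons with a bounded number of chords contribute.

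The complex for $N(a,b)$ is the same, with $\mathcal A(\psi)$ replaced by the tensor product of the polygon modules of $(S,\boldsymbol\alpha,a)$ and $(S,b,\boldsymbol\beta)$. Its generators lie over the grid $\Z/|a|\times\Z/|b|$, where $|\cdot|$ is the word length.

\step{Step 1. Rectangles.}
Let $u,u'$ be reduced words of length $L$. A {\it $(u,u')$--rectangle} consists of lifts $\alpha_1,\dots,\alpha_L$ of arcs of $\boldsymbol\alpha$ to the universal cover, spelling $u$, and lifts $\beta_1,\dots,\beta_L$ of arcs of $\psi(\boldsymbol\beta)$, spelling $u'$, such that each $\alpha_i$ crosses each $\beta_l$.

There is a constant $\rho$, depending only on $\mathcal P$, with the following property. If a contributing polygon has a corner $\alpha_i\cap\beta_l$ more than $\rho$ steps from the border, then its other corner lies between $\alpha_1$ and $\alpha_L$, and between $\beta_1$ and $\beta_L$. So the other corner is some $\alpha_{i'}\cap\beta_{l'}$. We cannot have both $i\ne i'$ and $l\ne l'$, because the convex polygon would then lie in the quadrilateral bounded by these four arcs, which misses the boundary of the surface. So the polygon has chords of only one kind, and it is determined by $u$ or by $u'$ alone. Thus, away from the border, the differential and its transpose depend only on $(u,u')$. They are the same as in a block labelled $(u,u')$ in the grid of $N(a,b)$.

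Call $(u,u')$ {\it good} if there are a cycle and a cocycle, supported more than $2\rho$ steps from the border, whose pairing is nonzero. Disjoint embedded good rectangles give independent homology classes.

\step{Step 2. Some words $u,u'$ of $\nu^+,\nu^-$ form a good pair.}
The orbits of a finite index subgroup of the mapping class group of $V$ are dense in the space of projective measured laminations. So we can take arbitrarily long curves $a,b$ as in (1), converging projectively to $\nu^+,\nu^-$. Then $i(a,b)\ge\varepsilon|a||b|$ for a fixed $\varepsilon>0$.

Cut the grid of $N(a,b)$ into $L\times L$ blocks and a negligible remainder. For fixed $L$, the proportion of blocks not labelled by words of $\nu^+,\nu^-$ tends to zero. Consider the cycles which vanish on those blocks, on the remainder, and near the borders of all blocks. They form a subspace of codimension at most $(C/L+o(1))|a||b|$ in the space of cycles, and each is a sum of cycles supported inside single blocks. The same holds for cocycles. If no pair of words of $\nu^+,\nu^-$ is good, these two subspaces are orthogonal, so
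\[
\dim SFH(N(a,b))\le(2C/L+o(1))|a||b|.
\]
For large $L$ this contradicts (1). Fix a good pair $(u,u')$.

\step{Step 3. Counting rectangles.}
Put $\iota_j=1+i(\partial V,\psi_j(\partial V))$. Apply (2) to the arcs of $\psi_j(\partial V)\cap V$, or to $\psi_j(\partial V)$ itself if there are no such arcs. We see that $u$ occurs $q_j$ times in $\psi_j(\partial V)$, with $q_j/\iota_j\to\infty$. So if $\alpha_1,\dots,\alpha_L$ spell $u$, then $q_j$ lifts of $\psi_j(\partial V)$ cross all of them. Every other strip between consecutive lifts lies over $\psi_j(V)$.

Since $|\boldsymbol\alpha\cap\partial V|$ and $|\boldsymbol\beta\cap\partial V|$ are fixed, all but boundedly many of these strips have two properties. The side on $\alpha_1$ misses the lifts of $\partial V$, and no lift of $\psi_j(\boldsymbol\beta)$ crosses the two long sides. The image under $\psi_j^{-1}$ of the side on $\alpha_1$ is then an essential arc in $V$ disjoint from $\psi_j^{-1}(\partial V)$. By (2) it contains $u'$ when $j$ is large. So the strip contains a $(u,u')$--rectangle.

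This rectangle embeds in $S$. Indeed, a deck transformation identifying two of its vertices would preserve the two geodesics bounding the strip, so it is trivial. Each rectangle meets a bounded number of the others, since it is determined by one vertex and the position of that vertex. Hence $E(\psi_j)\ge q_j/C-C$.
\end{proof}

We need two cases of hypothesis (1). In the first,
\begin{equation}\label{eq:Slit}
N_\psi=(S\times[0,1])\big/\big((x,1)\sim(\psi(x),0)\text{ for }x\in V\big),
\end{equation}
with $R_+=(S\setminus V)\times1$ and $R_-=(S\setminus\psi(V))\times0$. The surface is $S\times\frac12$, with its boundary perturbed to cross the suture twice.

\begin{lem}\label{lem:Test}
Hypothesis (1) holds for (\ref{eq:Slit}) if $\chi(V)\le-2$. It holds for $N_\psi=M_\psi(\partial V)$ if $V$ is a one-holed torus.
\end{lem}
\begin{proof}
In the second case, $N(a,b)$ is the connected sum of a product, $S^1\times S^2$, and a lens space of order $i(a,b)$.

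In the first case, assume that $i(a,b)>0$. By (F2) we may split off the two copies of $(S\setminus V)\times I$. What remains is $V\times I$ with two $2$--handles, and with three parallel sutures on each component of $\partial V\times I$. To get a Heegaard diagram, cap off $V$ to a closed surface $\widehat V$ with marked points $z_1,\dots,z_\ell$. At each $z_i$, take the connected sum with a sphere containing two circles that meet twice. Three of the four bigons in this sphere contain sutures, and the fourth contains the neck. There are no periodic domains, and there are $2^\ell i(a,b)$ generators. We claim that the differential vanishes when the necks are long.

A nonnegative class of index one has multiplicity $m_i\in\{0,1\}$ at the $i$th neck. Its part $\phi$ in $\widehat V$ has Maslov index $1+\sum m_i$. If the class has holomorphic representatives for arbitrarily long necks, then $\phi$ has a broken representative, as in \cite[Section~5]{OSzLink}. Suppose first that this consists of disks. Then its index is twice its Euler measure. This is at most $\sum m_i$, because every region of positive Euler measure is a bigon containing some $z_i$. So there must be a closed component covering $\widehat V$. Then every $m_i=1$ and the other components are constant, so $\phi=[\widehat V]$. This gives $4-2g(V)=1+\ell$, that is, $\chi(V)=-1$.
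\end{proof}

The next lemma will provide hypothesis (2).

\begin{lem}\label{lem:Lam}
Suppose that $d_W(\Lambda_j^+,\Lambda_j^-)\to\infty$, while $d_{W_0}(\Lambda_j^+,\Lambda_j^-)$ is uniformly bounded for proper non-annular $W_0\subset W$. After passing to a subsequence and applying homeomorphisms supported in $W$, there are measured laminations $\nu^{\pm}$ in $W$ with $i(\nu^+,\nu^-)>0$ and the following property. Any sequence of arcs or multicurves $y_j$ with $d_W(y_j,\Lambda_j^{\pm})$ bounded winds along $\nu^{\pm}$.
\end{lem}
\begin{proof}
We use the basic properties of hierarchies \cite{MM}, and the fact that a bound on all the projection distances between two curves bounds their intersection number \cite{CR}. Take a tight geodesic $(x_{j,s})_s$ between the projections of $\Lambda_j^{\pm}$ to $W$. Let $\theta_j(s)$ be the largest value of $d_c(\Lambda_j^+,\Lambda_j^-)$ over the annuli whose cores $c$ are within distance one of $x_{j,s}$. Consider the limits of the sequences $\theta_j$, centered at points whose distances to both ends tend to infinity. They form a compact shift-invariant subset of $(\mathbb N\cup\{\infty\})^{\Z}$. By Poincar\'e recurrence for an invariant measure, some limit has either no infinite entry or infinitely many. We center the geodesics accordingly.

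In the first case, $i(x_{j,s},x_{j,s'})$ is bounded in $j$ for every $s,s'$. Since $x_{j,0}\cup x_{j,3}$ fills $W$, we may assume that each $x_{j,s}$ is eventually independent of $j$. The resulting bi-infinite geodesic ends at two distinct filling laminations $\nu^{\pm}$. A sequence $y_j$ as in the statement converges to $\nu^{\pm}$ in the Gromov boundary, so its Hausdorff limits contain $\nu^{\pm}$ \cite{Kl}.

In the second case, there are intersecting curves $c_j,c_j'$ at bounded distance from each other, far from both ends, whose annular distances $d(\Lambda_j^+,\Lambda_j^-)$ tend to infinity. Both occur in the hierarchy. So all non-annular projection distances between $c_j$ and $c_j'$ are bounded, and only boundedly many annular ones are large. If one of them tends to infinity, replace $c_j'$ by the core of that annulus, which lies between $c_j$ and $c_j'$ in the time order. After finitely many replacements $i(c_j,c_j')$ is bounded, and we may assume that the pair $(c,c')$ is constant. By Behrstock's inequality \cite{Beh}, we can name the curves so that $d_c(\Lambda_j^-,c')$ and $d_{c'}(c,\Lambda_j^+)$ tend to infinity. By the bounded geodesic image theorem, the same holds with $y_j$ in place of $\Lambda_j^{\pm}$. Take $\nu^-=c$ and $\nu^+=c'$.
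\end{proof}

\subsection{One-holed tori}

\begin{lem}\label{lem:Bundle}
Let $V$ be a one-holed torus in the fiber of a hyperbolic L--space knot $K$, with $c=\partial V$ nonperipheral. Then $M(c)$ has no connected summand which is a torus bundle with the capped-off surface $\widehat V$ as its fiber.
\end{lem}
\begin{proof}
Suppose that it has one. By Lemma~\ref{lem:Hyp}, for large $p$ the L--space $Y=S^3_p(K)$ has $Y\setminus c$ hyperbolic. The bundle is a summand of $S^3_0(c)$, so its first homology is $\Z$. Hence $Y_0(c)$ is the connected sum of the bundle and a manifold $L$ with $H_1(L)=\Z/p$. Let $Z$ be the sutured manifold $Y\setminus V$. Then $SFH(Z)=\HFK(Y,c,1)$, and attaching a $2$--handle along the suture turns $Z$ into $(T^2\times I)\#L$.

The twisted $\HF$ of a torus bundle has dimension two \cite{AP}. So in each Spin$^c$ structure $\mathfrak s$ on $Y$, Lemma~\ref{lem:Ineq}(c) gives $l_{\mathfrak s}\le e_{\mathfrak s}\le l_{\mathfrak s}+1$, where $l_{\mathfrak s}=\dim\HF(L,\mathfrak s)$ is odd. The Euler characteristic of $SFH(Z)$ is the torsion of $(Z,R_-)$ \cite{FJR}. This equals the torsion of $((T^2\times I)\#L,T^2)$, which is $\sum_{x\in H_1(L)}x$ up to a unit. So $e_{\mathfrak s}$ is odd too, and $\dim SFH(Z)=\dim\HF(L)$.

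Reglue $Y$ along $V$ to get $Y^*$ with $Y^*_0(c)=T^3\#L$. By Lemma~\ref{lem:Ineq}(c), the torsion Spin$^c$ structures already account for all of $\HFK(Y^*,c,\pm1)$. So in a nontorsion Spin$^c$ structure, $\hat v$ and $\hat h$ are isomorphisms on homology. By adjunction in $T^3\#L$, the map $\hat v_*+t\hat h_*$ is invertible for every nonzero $t\in\overline{\F}$. This forces its domain to be zero. Thus $\HFK(Y^*,c)$ is supported in torsion Spin$^c$ structures. By (F3), the closed classes in $Y^*\setminus c$ are represented by incompressible tori.

These classes meet $V$ in all the classes of $H_1(V)$, and $H_1(V)$ injects into $H_1(Z)$. Cutting the tori along $V$, we find product annuli in $Z$ with two different slopes in $V$. So the characteristic $I$--bundle of $Z$ contains $V\times I$, and $Y\setminus c$ contains a bundle with fiber $V$. Being hyperbolic, $Y\setminus c$ equals this bundle. Then $Y_0(c)$ is irreducible, a contradiction.
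\end{proof}

\subsection{Proof of Theorem~\ref{thm:Sub}}

Suppose that the theorem fails. Then there are hyperbolic L--space knots $K_j$ of genus $g$ and subsurfaces $W_j$ with $d_{W_j}(\Lambda_j^+,\Lambda_j^-)\to\infty$. Choose such a sequence with the least complexity of $W_j$, so that Lemma~\ref{lem:Lam} applies. We drop $j$ from the notation, and pass to subsequences so that all topological types are constant. The letter $C$ denotes constants independent of $j$.

The monodromy $\varphi\colon F\to F$ has no fixed point \cite[Theorem~1.1]{NiFP}. By \cite[Theorem~1.4]{AFT}, a bound on the number of fixed points bounds the stable translation length in the curve graph, and it bounds $d_W(\Lambda^+,\Lambda^-)$ whenever $W$ meets $\varphi(W)$ essentially. So $W$ is disjoint from $\varphi(W)$. In particular, it is not adjacent to $\partial F$.

\step{Step 1. The first return.}
Let $V$ be the union of $W$ and those complementary components which do not contain $\partial F$. No translate of $V$ can be isotoped into $V$, since $\varphi$ is pseudo-Anosov. It follows that $V$ is disjoint from $\varphi^l(V)$ whenever $W$ is disjoint from $\varphi^l(W)$. Let $k$ be maximal such that $V,\dots,\varphi^{k-1}(V)$ are disjoint. Then $k\le2g$, the subsurfaces $W$ and $\varphi^k(W)$ overlap, and $\varphi^{\pm k}(\partial V)$ cuts $W$. By Behrstock's inequality, $d_W(\varphi^{\pm k}(\partial V),\Lambda^{\pm})\le C$, after naming the laminations suitably. Put
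\[
\iota=1+i(\partial V,\varphi^k(\partial V)),\qquad F'=F\setminus\big(\varphi(V)\cup\dots\cup\varphi^{k-1}(V)\big).
\]
Attach bands to $\partial F'$ to get a connected surface $S$ with connected boundary. Both $V$ and $\varphi^k(V)$ have connected complements in $S$, so $\varphi^k|_V$ extends to a diffeomorphism $\psi$ of $S$. Every essential arc of $V$ cuts $W$. So by Lemma~\ref{lem:Lam}, we may assume that the maps $\psi$ satisfy hypothesis (2) of Proposition~\ref{prop:Growth}.

\step{Step 2. An upper bound.}
Let $T$ be a product of twists along the components of $\partial V$, with exponents $0$ or $\pm1$. Since $r_d(\varphi)\le1$, Lemmas~\ref{lem:Ineq}(a) and~\ref{lem:Lspace}(b) give
\begin{equation}\label{eq:Upper}
\sum_{d\le k}r_d(\varphi T)\le C\iota.
\end{equation}
Apply Lemma~\ref{lem:Ineq}(b) to one component of $\partial V$ at a time. It follows that the summand of $\HFL(K\cup\partial V)$ of depth at most $k$ has dimension at most $C\iota$.

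\step{Step 3. A decomposition.}
For $0\le l\le k$, let $F_l=F\setminus(V\cup\dots\cup\varphi^{l-1}(V))$. Extend its new boundary components along the flow to the link $\partial V$. We get a surface in the exterior of $K\cup\partial V$ with $[F_l]=[F]-l[V]$. Decomposing along $F_k$ gives $F'\times[0,1]$, with $V\times1$ glued to $\varphi^k(V)\times0$. Up to product handles, this is the manifold $N_\psi$ of (\ref{eq:Slit}), and $F'\times\frac12$ is a copy of $F_{k-1}$.

Let $d_l$ be the depth with respect to $F_l$. It is an affine function of $l$, since $[F_l]$, $\chi(F_l)$ and $|\partial F_l|$ are. By (F2), $SFH(N_\psi)$ is the summand with $d_k=0$, and on this summand $d_0=k\,d_{k-1}$. The surface $F$ is norm minimizing and $\chi(F)=\chi(F_k)+k\chi(V)$, so the Thurston norm is additive on $[F_k]$ and $[V]$. By (F3), the summand with $d_k=d_{k-1}=0$ is nonzero. On $SFH(N_\psi)$, the function $d_{k-1}$ differs from the depth for $S$ by a constant, so it is at most that depth. Hence the depth one summand of $SFH(N_\psi)$ has $d_0\le k$.

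By Step 2, $E(\psi)\le C\iota$. If $\chi(V)\le-2$, this contradicts Proposition~\ref{prop:Growth} and Lemma~\ref{lem:Test}.

\step{Step 4. The case of a one-holed torus.}
Now let $V=W$ be a one-holed torus with boundary $c$. Then $i(c,\varphi^k(c))\ge4$, since a single essential arc does not separate $V$. Here $d_l=d_0-lA$, where $A$ is the Alexander grading of $c$ with a suitable orientation. Let $e$ be the dimension of $\HFL(K\cup c)$ at $(d_0,A)=(k,1)$. By Step 3, this is the dimension of $SFH(N_\psi)$ one step above its lowest nonzero depth.

The same description applies to the link formed by $c$ and the binding of $(S,\psi)$, with $k$ replaced by $1$. Applying Lemma~\ref{lem:Ineq}(c) to both links, and using Lemma~\ref{lem:Fix}, we get
\[
2\,i(c,\varphi^k(c))=2\tau_1(\psi,c)\le2e\le2\tau_k(\varphi,c)+4r_k(\varphi).
\]
Let $(\widehat S,\hat\psi)$ be given by Lemma~\ref{lem:Lspace}(b). The surface $\widehat S$ is $F$ with $\varphi(V),\dots,\varphi^{k-1}(V)$ replaced by disks, and we can take $\hat\psi|_V=\varphi^k|_V$. By Lemma~\ref{lem:Bundle}, $\hat\psi(c)$ is not isotopic to $c$ in $\widehat S$. Since $r_k(\varphi)\le1$, we obtain
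\[
i_{\widehat S}(c,\hat\psi(c))\ge\tau_k(\varphi,c)\ge i(c,\varphi^k(c))-2.
\]
So at most one bigon is removed in passing from $F$ to $\widehat S$. This moves the projections of $\varphi^{\pm k}(c)$ to $V$ by a bounded distance. Hence the maps $\hat\psi$ also satisfy hypothesis (2).

By Proposition~\ref{prop:Growth} and Lemma~\ref{lem:Test}, the dimension of the untwisted depth one summand of $SFH(M_{\hat\psi}(c))$ grows faster than $\iota$. But this is the summand of $SFH(M(c))$ of depth at most $k$. By the surgery exact triangle and (\ref{eq:Upper}), its dimension is at most $C\iota$. This contradiction proves Theorem~\ref{thm:Sub}.\qed

\section{Large twists}\label{sect:Twist}

In this section, we prove Theorem~\ref{thm:Twist}. The integers $n_i=n_i(j)$ have fixed signs, and $|n_i|\to\infty$.

\subsection{Large families of complexes}

Let $I$ be a finite set and $\cO=\F[t_i^{\pm1}:i\in I]$. A {\it bounded family} is a sequence $C=C(j)$ of based, finitely generated, free complexes over $\cO$, such that the exponents in the differentials are bounded independently of $j$. Bounded maps and homotopies are defined in the same way.

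The basis extends $C$ to a free sheaf $\mathcal L$ on $(\mathbb P^1)^I$, and $\overline C=\mathcal L+\partial\mathcal L$ is a coherent sheaf with a differential. Let $\Delta$ be the toric boundary, and let $\Theta=\sum n_i\{t_i=\infty\}$. For all large $r$, a bounded chain map $f\colon C\to C'$ induces a map on \v Cech hypercohomology
\[
\mathbb H\big(\overline C(\Theta-r\Delta)\big)\to\mathbb H\big(\overline{C'}(\Theta+r\Delta)\big).
\]
We call $f$ {\it large} if, for every large $r$, the rank of this map tends to infinity with $j$. We call $C$ large if its identity map is large. This notion is unchanged by bounded homotopies, and by using other extensions which differ by bounded multiples of $\Delta$. If a large map factors through $C$ by bounded maps, then $C$ is large. When $I=\emptyset$, being large means that $\dim H_*(C)\to\infty$.

\begin{lem}\label{lem:Toric}
Let $\emptyset\ne I_0\subset I$ and $\cO_0=\F[t_i^{\pm1}:i\in I_0]$. Let $\mathbf a_i\in\Z^{I_0}$, $i\in I$, be nonzero and pairwise non-proportional, with the $\mathbf a_i$, $i\in I_0$, forming the standard basis. Let $\cK$ be the Koszul complex over $\cO$ of the elements $t_i+t^{\mathbf a_i}$, $i\notin I_0$. Then multiplication by any nonzero $s\in\cO_0$ is a large map $\cK\to\cK$.
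\end{lem}
\begin{proof}
Let $\Sigma$ be the toric variety whose fan is cut out by the hyperplanes $\mathbf a_i^{\perp}$. It maps to $(\mathbb P^1)^I$, and $\cK$ resolves the image of its open torus. A morphism in the derived category of the complement of $\Delta$ extends after twisting by a multiple of $\Delta$. So we may replace $\overline{\cK}$ by the structure sheaf of $\Sigma$.

The divisor $\Theta$ corresponds to the function $\theta(\xi)=\sum n_i\max(0,\langle\mathbf a_i,\xi\rangle)$. Its cohomology splits according to weights $u\in\Z^{I_0}$. The \v Cech complex in weight $u$ depends only on the position of $u$ relative to the walls $\langle u,\xi\rangle=\theta(\xi)$, where $\xi$ runs over the rays of the fan \cite[Section~3.5]{Fulton}. Its Euler characteristic $\chi(u)$ is the sum of $(-1)^{\mathrm{codim}\,\sigma}$ over the cones $\sigma$ on which $u\le\theta$.

We claim that $\chi\ne0$ on some ball which misses the walls and whose radius tends to infinity. We induct on the dimension, the case of a point being trivial. The functions $|\langle\mathbf a_i,\cdot\rangle|$ are linearly independent, and they are determined by their values on the rays. So we can choose a ray $\xi$ for which
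\[
|\theta(\xi)+\theta(-\xi)|=\Big|\sum n_i\,|\langle\mathbf a_i,\xi\rangle|\Big|\to\infty.
\]
Thus the wall of $\xi$ is far from the only wall parallel to it. Up to sign and translation, the jump of $\chi$ across this wall is the analogous function for the vectors $\mathbf a_i\in\xi^{\perp}$. By induction, the jump is nonzero on a large ball in the wall. There are boundedly many other walls, in fixed directions, so a large part of this ball is far from all of them. The ball that we want lies on one side of this part.

Twisting by $r\Delta$ moves the walls a bounded distance. So for weights well inside our ball, all the weight spaces are identified with one nonzero vector space, and monomials act by translating the weights. By considering leading terms, multiplication by $s$ is injective on the sum of these weight spaces.
\end{proof}

\subsection{Solid tori}

Let $Q$ be the complement of a link in a knot exterior. We call the new boundary tori {\it cusps}. Let $\cM(Q)$ be the bordered sutured type $A$ module of $Q$, over a tensor product of torus algebras \cite{LOT,Zarev}. We use it with twisted coefficients, which only record the homology classes of domains and do not affect the invariance and pairing theorems. Each filling leaves a spherical boundary component. We ignore the resulting factors of $\F^2$.

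Each cusp has a preferred slope $\lambda$. Parametrize the cusp so that the $\lambda$--filling has the type $D$ structure $\delta p=(\rho_1+\rho_3)q$ \cite[Section~11.2]{LOT}. Twisted by its core, this becomes the infinite zigzag
\[
\mathcal Z:\qquad\delta p_w=\rho_1q_w+\rho_3q_{w+1},\quad w\in\Z,
\]
on which $t$ acts by translation. Up to reindexing by a sign and a bounded shift, the fillings at distance one from $\lambda$ are the following loops, for $n>0$. The structure $D_n$ is the part of $\mathcal Z$ from $q_0$ to $q_n$, closed up by an arrow $\rho_{23}$ from $q_n$ to $q_0$. The structure $D_{-n}$ is the part from $p_0$ to $p_n$, closed up by an arrow $\rho_{12}$ from $p_0$ to $p_n$. Directed paths in these structures have length at most two. So pairing them with a fixed module, map or homotopy gives a bounded family.

\begin{lem}\label{lem:Fill}
Pair one cusp of a fixed module with $\mathcal Z$, using the variable $t_i$, and pair the others with zigzags or loops. If the resulting family is large, then so is the family obtained by replacing this $\mathcal Z$ with $D_{n_i}$.
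\end{lem}
\begin{proof}
Extend $\mathcal Z$ over $\mathbb P^1$ by placing $p$ in $\cO_{\mathbb P^1}(-1)$ and $q$ in $\cO_{\mathbb P^1}$. The cohomology of a positive twist is a finite zigzag ending in $q$'s. That of a negative twist is a finite zigzag ending in $p$'s. So after pushing forward along this $\mathbb P^1$, the map in the definition of largeness is induced by the inclusion of a shorter zigzag into a longer one, or by the projection of a longer zigzag onto a shorter one.

The inclusion factors through $D_n$. Indeed, $D_n$ contains the shorter zigzag, and it maps to the longer one by $q_n\mapsto q_n+\rho_2p_{-1}$ and the identity on the other generators. Dually, the projection factors through $D_{-n}$, using $q_0\mapsto\rho_2p_n$.
\end{proof}

\begin{lem}\label{lem:Local}
Let $\cM$ be a finitely generated module for several cusps, with coefficients in $\cO_0$. Suppose that over the fraction field of $\cO_0$, pairing any one cusp with $\mathcal Z$ gives an acyclic module, while $C=\cM\boxtimes\bigotimes D_{n_i}$ is not acyclic. Then multiplication by some fixed nonzero $s\in\cO_0$ factors as $\cO_0\to C\to\cO_0$ by bounded maps, for large $j$.
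\end{lem}
\begin{proof}
Work over the fraction field. For each cusp, choose a translation invariant contracting homotopy of $\cM\boxtimes\mathcal Z$, as a module over the other torus algebras. It moves generators a bounded distance along the zigzag. Cut it off near the closing arrow of $D_n$. We see that the identity is homotopic to a map which kills the generators far from this arrow, and whose image lies near the arrow. This holds when the other cusps are paired with loops or with parts of loops.

So there are a substructure $E\subset D_n$ and a quotient $D_n\to E'$, both fixed neighborhoods of the closing arrow, which induce a surjection and an injection on homology. Doing this for one cusp at a time, we get maps
\[
\cM\boxtimes\textstyle\bigotimes E\to C\to\cM\boxtimes\bigotimes E'
\]
whose composite is independent of $j$ and nonzero on homology. Choose a cycle on the left and a cocycle on the right with nonzero pairing, and clear denominators.
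\end{proof}

\subsection{Finding a disk}

Suppose that there is a sequence $K_j$ as in Theorem~\ref{thm:Twist}. Let $M_j$ be the exterior of $K_j$, and let $X$ be the common exterior of the curves $c_i$. Let $\lambda_i$ be their surface framings.

\begin{prop}\label{prop:Disk}
For infinitely many $j$, there is an $i\ne1$ such that $\lambda_i$ bounds a disk $D$ in $M_j(c_1)\setminus c_i$ with $D\cdot c_1^*\ne0$.
\end{prop}
\begin{proof}
Suppose not. Let $Q$ be $X$ filled along $\lambda_1$, and put $\eta=c_1^*$. Twist $\cM(Q)$ by $\eta$, using the variable $t_1$, and pair each cusp with its loop $D_{n_i}$. We will show that the resulting family $C_Q$ is large along a subsequence. By the pairing theorem and Lemma~\ref{lem:Fill}, $\dim\HFK(K_j)$ is then unbounded. This is absurd, since it is at most $2g(K_j)+1$.

\step{Step 1. Removing cusps.}
Suppose that the preferred slopes of two cusps $d,d'$ cobound an annulus which has zero intersection with $\eta$. Twisting along it replaces $(n_d,n_{d'})$ by $(n_d+n_{d'},0)$. This changes $C_Q$ by a bounded equivalence, because $\eta$ is homologous to a cycle missing a neighborhood of the annulus and the two cusps. Similarly, if the preferred slope of $d$ bounds a disk which has zero intersection with $\eta$, we can replace $n_d$ by $0$. Whenever a coefficient is constant on a subsequence, we fill that cusp.

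After finitely many steps, $Q$ has no such annulus or disk, and the remaining coefficients tend to infinity. The fillings of $Q$ are still the $M_j(c_1)$, with $\eta$ homologous to $c_1^*$. By our assumption, no preferred slope bounds any disk in $Q$.

\step{Step 2. Destabilizing.}
The manifold $Q$ is some $M_\psi(c)$, described by $(S,\alpha,\beta)$ as in Subsection~\ref{subsect:Destab}, with curves removed from distinct levels of $S\times(0,1)$. Choose such a description with $S$ of least genus. A {\it chain} is a sequence $\alpha,e_1,\dots,e_p,\beta$, with $p\ge0$, where the $e_l$ are removed curves of increasing height and consecutive terms intersect essentially. Call a removed curve {\it reachable} if it ends such a sequence starting at $\alpha$. Disjoint curves at adjacent heights can be exchanged.

If there is no chain, then $\alpha$ and $\beta$ are disjoint. We can push the unreachable curves down into $S_\alpha$, and the reachable ones up into $S_\beta$. If $\alpha$ and $\beta$ were not isotopic, we could destabilize while keeping the removed curves in levels, and lower the genus. So they are isotopic, and by Lemma~\ref{lem:Lspace}(a) they separate. In this case we put $p=0$.

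If there is a chain, give weight $m$ to the removed curves which bound one-holed tori in $S$, and weight $1$ to the others. Choose a chain of greatest weight $w$. For a reachable curve $d$, let $b(d)$ be the greatest weight of a sequence from $\alpha$ to $d$, and let $J_d=(b(d)-\mathrm{weight}(d),b(d)]$. Intersecting curves have disjoint intervals, ordered by height, and the intervals $J_{e_l}$ tile $(0,w]$. We sort the curves as follows.
\begin{itemize}
\item The unreachable curves are pushed into $S_\alpha$.
\item The curves with $b(d)>w$ miss $\beta$, and are pushed into $S_\beta$.
\item Any other curve $d$ is moved next to some $e_l$ with $J_d\cap J_{e_l}\ne\emptyset$. It is disjoint from $e_l$. If $d$ bounds a one-holed torus, we choose $e_l$ to bound one too. This is possible because there are fewer than $m$ curves.
\end{itemize}

Fill the cusps $e_1,\dots,e_p$ along their preferred slopes. Every other removed curve now lies in a copy of one of the thin surfaces $S_\alpha,S_{e_1},\dots,S_{e_p}$. By Step 1 and our choices, it is essential there, unless it was moved next to some $e_l$ and is parallel to it. In the latter case we call it {\it parallel}.

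\step{Step 3. The parallel curves.}
Let $I_0$ consist of the index $1$ and the $e_l$, and let $I$ consist of $I_0$ and the parallel curves. Fill the parallel curves along their preferred slopes too. The result is $Q'\#(\#S^1\times S^2)$, with one summand for each parallel curve $d$, where $Q'$ is obtained by forgetting these curves.

The sphere of $d$ is the annulus from $d$ to $e_l$, capped off by two disks. It meets each of the two cores once, and it meets $\eta$ algebraically $a_d$ times. So pairing these cusps of $\cM(Q)$ with zigzags gives $\cK\otimes_{\cO_0}\cM(Q')$. Here $\cK$ is as in Lemma~\ref{lem:Toric}, with $\mathbf a_d=\pm(\mathbf a_{e_l}+a_d\mathbf a_1)$. By Step 1, the numbers $a_d$ for a given $e_l$ are nonzero and distinct. So the vectors $\mathbf a_i$, $i\in I$, are pairwise non-proportional.

\step{Step 4. The remaining cusps.}
We check that the depth one summand of $\cM(Q')$ satisfies the hypotheses of Lemma~\ref{lem:Local}. The twisting is nontrivial on every closed component of a thin surface. For $S_{e_l}$ this is because the core $e_l^*$ meets that component once, and for $S_\alpha$ it follows from Lemma~\ref{lem:Lspace}(a). So the proof of Lemma~\ref{lem:Thin}, applied in each idempotent, gives the acyclicity.

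Let $Q''$ be $Q'$ with each remaining cusp filled according to its coefficient. We must show that its twisted depth one summand is nonzero. If there is no chain, $Q''$ is a connected sum of bundles and this follows from the K\"unneth formula.

Otherwise, the thin surfaces cut $Q''$ into pieces, each of which is $S\times I$ with $2$--handles attached along two intersecting curves. The only compressing disks on one side of $S$ are the handle itself and those bounded by one-holed tori containing its attaching curve. So by \cite{CG}, the piece is irreducible with incompressible horizontal boundary, unless both curves lie in a one-holed torus. In that case it is the connected sum of a product and a lens space. Hence $Q''$ is irreducible up to lens space summands.

Replace each surgery on $e_l$ by the twist $T_{e_l}^n$. By Lemma~\ref{lem:Fix}, the resulting manifold has an untwisted depth one summand of dimension at least
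\[
i(\alpha,T_{e_1}^n\cdots T_{e_p}^n\beta)=n^p\,i(\alpha,e_1)\,i(e_1,e_2)\cdots i(e_p,\beta)+O(n^{p-1}).
\]
(Inserting the fixed twists which come from the other cusps does not change the leading term.) By repeated use of the surgery exact triangle, this dimension is at most $n^p$ times the one for $Q''$, plus $O(n^{p-1})$. So the untwisted summand for $Q''$ is nonzero. By (F1) the thin surface is taut, and by (F4) the twisted summand is nonzero.

Now Lemma~\ref{lem:Local} shows that multiplication by some $s\ne0$ on $\cK$ factors through $\cK\otimes\cM(Q')$ paired with the loops. This family is large by Lemma~\ref{lem:Toric}, and so $C_Q$ is large by Lemma~\ref{lem:Fill}.
\end{proof}

\subsection{Disks in an L--space}

\begin{prop}\label{prop:Strict}
Let $c_1,c_2$ be null-homologous knots in an L--space $Y$, with framings $\lambda_1,\lambda_2$ and hyperbolic exterior. Let $\tau(c_i)$ be the dimension of $\HF(Y_{\lambda_i}(c_i))$, twisted by the core $c_i^*$. Suppose that $\lambda_2$ bounds a disk $D$ in $Y_{\lambda_1}(c_1)\setminus c_2$ with $e=D\cdot c_1^*\ne0$. Then $\tau(c_2)>\tau(c_1)$.
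\end{prop}
\begin{proof}
Surgery on both knots gives $Y'=Y_{\lambda_1}(c_1)\#(S^1\times S^2)$. Let $J_1,J_2\subset Y'$ be the cores, and let $P$ be the sphere obtained from $D$. Orient them so that $J_1\cdot P=e>0$ and $J_2\cdot P=-1$. Twisted by both cores, $\widehat{CF}(Y')$ is the cone of $t_1^e+t_2$ on the twisted complex of $Y_{\lambda_1}(c_1)$.

Apply (\ref{eq:Cone}) to $J_1$, over the field $\F(t_2)$. Then $H_*(B)$ has dimension $e\,\tau(c_1)$. The complex $A$ becomes acyclic when $\sU$ or $\sV$ is inverted. So $H_*(A)$ is finite dimensional, $\sU$ and $\sV$ act nilpotently on it, and $v_*=h_*=0$. Hence
\[
\tau(c_2)=\dim H_*(A)+e\,\tau(c_1).
\]
Suppose that $\tau(c_2)\le\tau(c_1)$. Then either $e=1$ or $\tau(c_1)=0$, and $H_*(A)=0$. By Lemma~\ref{lem:Ineq}(b), $\HFK(Y',J_1)$ twisted by $J_2$ is zero. Also $\HFK(Y',J_2)$ twisted by $J_1$ is zero, since $J_2$ meets $P$ once.

The class of $P$ in the link exterior has positive Thurston norm. By (F3), there is a Spin$^c$ structure $\mathfrak s$ on $Y'$ with $\langle c_1(\mathfrak s),[P]\rangle\ne0$ and $\HFL(J_1\cup J_2,\mathfrak s)\ne0$. Let $C$ be the corresponding link Floer complex over $\F[[\sU_1,\sV_1,\sU_2,\sV_2]]$, and let $A'=C/(\sU_1\sV_1,\sU_2\sV_2)$.

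We claim that $H_*(A')$ is supported at the maximal ideal. First invert one variable of each pair. This gives a twisted complex of $Y'$, with $t_i=\sV_i$ or $t_i=\sU_i^{-1}$. If $\tau(c_1)=0$, its homology is annihilated by a nonzero polynomial in $t_1$, which is now a unit. So let $e=1$. If we invert one $\sU$ and one $\sV$, then $t_1+t_2$ is a unit. If we invert both $\sV$'s or both $\sU$'s, the Spin$^c$ structure is $\mathfrak s$ or $\mathfrak s\pm\mathrm{PD}[J_1+J_2]$. Its Chern class is nonzero on $P$, so the homology vanishes by (F1). The remaining non-maximal primes are the generic points of the four axes. There the fiber of $A'$ computes one of the two twisted knot Floer groups above, which are zero. This proves the claim.

Next, $\dim H_*(A')\ge4$. Indeed, $\sU_1\sV_1$ and $\sU_2\sV_2$ are homotopic on $C$, so $H_*(A')$ is two copies of $H_*(C/\sU_1\sV_1)$. The module $H_*(C)$ is nonzero, so $\sU_1\sV_1$ has a nonzero cokernel on it. If this cokernel has dimension one, then $H_*(C)=\F$ by Nakayama's lemma, and the kernel is nonzero as well.

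Finally, consider the surgery square for $J_1\cup J_2$ which computes $\HF(Y)\otimes\F^2$. The complex $A'$ is a summand of its initial vertex. By keeping $v$ and $h$ separate in each direction, we factor the map from $A'$ to the rest of the square through a complex $B'$ with eight terms. The map $A'\to B'$ is linear over the polynomial ring in the four variables, and on each term of $B'$ one of the variables acts invertibly. So the local cohomology of $B'$ at the maximal ideal vanishes, while $A'$ is equivalent to its own local cohomology. Hence the map is zero on homology, and $\HF(Y)\otimes\F^2$ surjects onto $H_*(A')$.

Since $c_1$ and $c_2$ are null-homologous, all of $A'$ lies over one Spin$^c$ structure on $Y$. There $\HF(Y)\otimes\F^2$ has dimension two, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Twist}]
By Thurston's hyperbolic Dehn surgery theorem, for each large $j$ there is an L--space $Y_j=S^3_{p_j}(K_j)$ in which every pair of the curves $c_i$ has hyperbolic exterior. The curves are null-homologous in $Y_j$, since they do not link $K_j$. After passing to a subsequence and renumbering, we may assume that $\tau(c_1)\ge\tau(c_i)$ in $Y_j$ for all $i$ and $j$. This contradicts Propositions~\ref{prop:Disk} and~\ref{prop:Strict}.
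\end{proof}

\section{Proof of the main theorem}\label{sect:Main}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Suppose first that there are infinitely many hyperbolic L--space knots $K_j$ of genus $g$, with monodromies $\varphi_j$. As in the proof of Theorem~\ref{thm:Sub}, their stable translation lengths in the curve graph are bounded. By Theorem~\ref{thm:Sub} and the distance formula \cite{MM}, so are their stable translation lengths in the pants graph. By Brock's comparison with the Weil--Petersson metric \cite{Brock}, each $\varphi_j$ moves some pants decomposition a bounded distance.

The pants graph has finitely many orbits of edges, and the stabilizer of a vertex is virtually generated by Dehn twists. So along a subsequence, $\varphi_j$ is conjugate to
\[
T_{\partial F}^{n_0(j)}\,\psi\,T_{c_1}^{n_1(j)}\cdots T_{c_m}^{n_m(j)},
\]
where $\psi$ and the nonperipheral curves $c_i$ are fixed. Choose the subsequence and this expression with $m$ minimal. Then $|n_i(j)|\to\infty$ for $i\ge1$. No two of the curves cobound a vertical annulus disjoint from the others, since their twists could be combined. So their exterior is hyperbolic by Lemma~\ref{lem:Hyp}. Filling it gives $S^3$, so $n_0(j)$ is bounded by the hyperbolic Dehn surgery theorem, and we can absorb it into $\psi$. Since the knots are distinct, $m\ge1$. This contradicts Theorem~\ref{thm:Twist}.

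Thus there are finitely many hyperbolic L--space knots of every genus. The same is true of torus knots. We treat satellites by induction on $g$, working up to mirror image. Let $K$ be a satellite L--space knot of genus $g$, and choose a companion torus as close to $K$ as possible. By \cite{BM2,HRW}, the companion is an L--space knot, and the pattern $P$ is a closed braid with $w\ge2$ strands. By Schubert's genus inequality, $w\le g$ and the companion has genus less than $g$. So there are finitely many companions. There are finitely many cable patterns of bounded genus, so we may assume that the exterior of $P$ in the solid torus is hyperbolic.

The gluing theorem of \cite{HRW} says that if an L--space splits along an incompressible torus, then every slope is an L--space slope for one of the two sides. Apply this to a large surgery on $K$. The integers of one sign are not L--space slopes of the companion. So for all $n$ of one sign, the knot $P_n\subset S^3$ obtained by adding $n$ full twists to $P$ has an L--space surgery. Its genus is bounded in terms of $g$ and $n$, since $P$ is a braid.

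By \cite{HK}, there is a universal constant $L$ such that filling a cusp along a slope of normalized length greater than $L$ gives a hyperbolic manifold, in which the core is a geodesic of length less than one. Of any two slopes at distance greater than $L^2$, one has normalized length greater than $L$. So for some universally bounded $n$, the knot $P_n$ is hyperbolic and its braid axis is a geodesic of length less than one. There are finitely many such knots $P_n$, and each has finitely many such geodesics. Hence there are finitely many patterns, and finitely many $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main}]
The generators of $\HFK$ of an L--space knot have distinct Maslov gradings \cite{OSzLens}, and these gradings force the vertical and horizontal differentials. So a knot with the same bigraded group is an L--space knot of the same genus. This proves (a). If $\pm p/q$--surgery on a nontrivial knot $K$ is an L--space, with $p,q>0$, then $p/q\ge2g(K)-1$ \cite{OSzRat}. This bounds both $g(K)$ and $q$. The unknot gives finitely many lens spaces of order $p$, and (b) follows.
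\end{proof}

\end{document}
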